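\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\covol}{covol}

\begin{document}
\title{Systems of $R$ cubic forms in $16R$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula, with a power saving, for every smooth complete intersection of $R$ integral cubic forms in $n\geq 16R$ variables. The Hasse principle follows. A theorem of Rydin Myerson requires $n\geq 25R$. We bound the measure of the set where the cubic exponential sum is large by comparing frequencies whose difference is rational, with two or three prime factors in the denominator. The resulting sums are estimated in terms of the successive minima of a symplectic lattice, which we then control on average.
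\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result}

Let $c=(c_1,\dots,c_R)$ be a system of cubic forms in $\Z[x_1,\dots,x_n]$. We always suppose that it defines a smooth complete intersection $V(c)\subset\mathbb{P}^{n-1}$, meaning that the Jacobian matrix has rank $R$ at every nonzero complex zero of $c$. Fix a box $\mathscr B\subset[-1,1]^n$ which is a product of intervals with lengths in $(0,1]$, and put
\[
N(P)=\#\{x\in\Z^n\cap P\mathscr B: c(x)=0\}.
\]
Birch~\cite{Birch} evaluated $N(P)$ asymptotically for $n\geq 8R^2+9R$. The following result replaced this by a condition linear in $R$.

\begin{theorem}[Rydin Myerson~\cite{RMcubic}]\label{thm:old}
If $n\geq 25R$, then for $P\geq 1$ we have
\begin{equation}\label{eq:HL}
N(P)=\mathfrak I\mathfrak S P^{n-3R}+O(P^{n-3R-\delta}),
\end{equation}
where $\delta>0$ depends only on $R$. The singular series $\mathfrak S$ is positive if $V(c)$ has a point over every $\mathbb{Q}_p$. The singular integral $\mathfrak I$ is positive if $c$ has a nonzero real zero in the interior of $\mathscr B$.
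\end{theorem}

Our result is as follows.

\begin{theorem}\label{thm:main}
The conclusions of Theorem~\ref{thm:old} hold whenever
\[
n\geq 16R.
\]
In particular $V(c)$ then satisfies the Hasse principle.
\end{theorem}

Three cubics can thus be treated in $48$ variables rather than $75$. Even for a single form, Birch's argument needs more than $16$ variables. Square-root cancellation suggests that $n\geq 6R+1$ is enough for \eqref{eq:HL}, and we remain well short of that conjecture.

\subsection{Related work}

For $R=1$ much more is known. The Hasse principle for smooth cubic hypersurfaces was proved by Heath-Brown~\cite{HB10} for $n\geq 10$ and by Hooley~\cite{Hooley} for $n\geq 9$. Bonolis, Browning, Glas and Wang~\cite{BBGW} have shown that every rational cubic form in ten variables has a nontrivial rational zero. For $R=2$, Northey and Vishe~\cite{NV} obtain the Hasse principle when $n\geq 39$; Theorem~\ref{thm:main} needs $n\geq 32$.

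For general $R$, Br\"udern and Wooley~\cite{BW} prove the Hasse principle for smooth diagonal systems with $n\geq 6R+1$. Dietmann and Wooley~\cite{DW} find a nontrivial rational zero of any system, smooth or not, with $n>30R^2$.

For smooth intersections of $R$ quadrics, Rydin Myerson~\cite{RMquad} proved the asymptotic formula when $n\geq 9R$, using a repulsion principle related to work of Bentkus and G\"otze~\cite{BG} and M\"uller~\cite{Muller}. Kim and Yeon~\cite{KY} have recently reached $n\geq 4R+1$. They bound quadratic sums by heights of symplectic lattices, following Marklof and Welsh~\cite{MW}, and estimate moments of these heights by the method of Eskin, Margulis and Mozes~\cite{EMM}. We draw on both approaches.

\subsection{Reduction to a large values estimate}

For $\alpha\in\T^R=(\R/\Z)^R$ write
\[
S(\alpha)=P^{-n}\sum_{x\in\Z^n\cap P\mathscr B}e(\alpha\cdot c(x)).
\]
The rest of the paper is devoted to the following bound.

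\begin{proposition}\label{prop:large}
There is an absolute constant $\eta\in(0,1)$ such that, if $n\geq 16R$, then for $0<X\leq 1$ we have
\[
\meas\{\alpha\in\T^R:|S(\alpha)|>X\}\ll P^{-3R+\eps}X^{\eta-1}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathfrak M(L)$ be the set of points $a/q+\gamma/P^3$ in $\T^R$ with $q\leq L$, $\gcd(a,q)=1$ and $|\gamma|\leq L$. The locus where the Jacobian of $c$ has rank less than $R$ has dimension at most $R$, by Lemma~\ref{lem:geom}(i) below. So if $L=P^\Delta$ with $\Delta\in(0,1]$ fixed, then Birch's form of Weyl's inequality \cite[Lemma~4.3]{Birch} gives $S(\alpha)\ll L^{-(n-R)/(8R)}P^\eps\ll L^{-1}$ outside $\mathfrak M(L)$. Integrating Proposition~\ref{prop:large} over $X\ll L^{-1}$, we get
\begin{equation}\label{eq:minor}
\int_{\T^R\setminus\mathfrak M(L)}|S(\alpha)|\,d\alpha\ll P^{-3R}L^{-\eta/2}.
\end{equation}

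Take $L=P^{1/(4R+6)}$. For large $P$ the arcs in $\mathfrak M(L)$ are disjoint, with total measure $O(L^{2R+1}P^{-3R})$. On them we have, by \cite[Lemma~5.1]{Birch},
\[
S(a/q+\gamma/P^3)=S_{q,a}S_\infty(\gamma)+O(L^2/P),
\]
where $S_{q,a}=q^{-n}\sum_{x\bmod q}e(a\cdot c(x)/q)$ and $S_\infty(\gamma)=\int_{\mathscr B}e(\gamma\cdot c(x))\,dx$. The error term integrates to $O(P^{-3R-1/2})$. Applying \eqref{eq:minor} with $L^{1/2}$ in place of $L$, we see that the part of
\begin{equation}\label{eq:abs}
\sum_{q\geq 1}\ \sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}\int_{\R^R}|S_{q,a}S_\infty(\gamma)|\,d\gamma
\end{equation}
with $L^{1/2}<\max(q,|\gamma|)\leq L$ is $O(L^{-\eta/4})$. As $P$ is arbitrary, this holds for every large $L$. Using it for $L^2,L^4,\dots$ shows that the part of \eqref{eq:abs} with $\max(q,|\gamma|)>L$ is $O(L^{-\eta/2})$.

Hence $\mathfrak S=\sum_{q,a}S_{q,a}$ and $\mathfrak I=\int S_\infty$ converge absolutely. Since $N(P)=P^n\int S$, we obtain \eqref{eq:HL} with $\delta=\eta/(8R+12)$. Given absolute convergence, $\mathfrak S$ is the product of the $p$-adic densities and $\mathfrak I$ is the real density. Their positivity follows in the usual way from Hensel's lemma and the implicit function theorem; see \cite[\S\S6--7]{Birch}.
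\end{proof}

\subsection{Outline of remaining steps}

Rydin Myerson shows that $S(\alpha)$ and $S(\alpha+\beta)$ cannot both be large when $\beta$ is a small real vector of suitable size. We take $\beta=a/q$ instead, where $q$ is a product of two or three primes of size $Q$.

\begin{enumerate}[(1)]
\item The product $S(\alpha+a/q)\overline{S(\alpha)}$ is an average, over shifts $h$, of sums in which the cubic part of the phase has period $q$. The quadratic part is a real form depending on $\alpha$ and $h$.
\item We apply the $q$-analogue of van der Corput's method, as in Heath-Brown~\cite{HBq} and Marmon~\cite{Marmon}. This saves $(Q/P)^{n/2}$, unless a lattice attached to the quadratic part has very short vectors. When $Q$ is a little below $P^{1/4}$ and $n\geq 16R$, the saving beats $P^{-6R}$.
\item Short vectors are approximate periods of the quadratic part. Averaging the cubic part along them, before differencing, recovers much of the loss.
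\item What remains of the loss is harmless on average over $\alpha$ and $h$.
\item So few pairs of large values differ by a fraction with denominator $q$. A counting argument turns this into a bound for the measure.
\end{enumerate}

\subsection{Structure of this paper}

Section~\ref{sec:geom} contains the geometry we need. The complete sums used in steps (2) and (3) are treated in \S\ref{sec:complete}, and the averages used in step (4) in \S\ref{sec:lattices}. We carry out steps (2) and (3) in \S\ref{sec:sums}, and prove Proposition~\ref{prop:large} in \S\ref{sec:final}.

\subsection{Notation}

From now on $n\geq 16R$, and $P$ and all primes are large in terms of $c$. Implied constants may depend on $c$ and on $\eps>0$, whose value may change from line to line. We write $e(t)=e^{2\pi it}$ and $t_+=\max(t,0)$. The supremum norm is $|\cdot|$, and $\|\cdot\|$ is the distance to the nearest integer vector. The symbol $\E$ denotes an average; $\E_h$ is always over $h\in\Z^n$ with $|h|\leq 2P$. For a periodic function $\phi$ on $\Z^n$, the mean of $|\phi|^2$ is $\|\phi\|_2^2$.

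Let $H_a(x)$ be the Hessian matrix of $a\cdot c$. Then $H_a(x)y=H_a(y)x$ and $H_a(x)x=2\nabla(a\cdot c)(x)$. On pairs of $n$-vectors we use the symplectic form $\omega((y,z),(y',z'))=y\cdot z'-y'\cdot z$.

\section{The Hessian matrices $H_a(x)$}\label{sec:geom}

A constructible set has \emph{bounded complexity} if it is a Boolean combination of $O(1)$ hypersurfaces of degree $O(1)$. Such a set has $O(1)$ isolated points. If it is defined over $\overline\F_p$ and has dimension $d$, then any cube of side $L$ with $1\leq L\ll p$ contains $O(L^d)$ integer points reducing into it. We use these standard consequences of B\'ezout's theorem freely.

For $a\neq 0$, let $\sigma(a)$ be the dimension of the affine cone $\nabla(a\cdot c)(x)=0$.

\begin{lemma}\label{lem:geom}
The following hold over $\mathbb C$ and over $\overline\F_p$.
\begin{enumerate}[(i)]
\item The set $Z=\{(a,x):a\neq0,\ \nabla(a\cdot c)(x)=0\}$ has dimension at most $R$. Hence $\sigma(a)\leq R-1$, and
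\begin{equation}\label{eq:sigma}
\sum_{a\in\F_p^R\setminus\{0\}}p^{\sigma(a)}\ll p^R.
\end{equation}
\item If $a\neq0$ and $U$ is a linear subspace, then $\{(x,y)\in U^2:H_a(x)y=0\}$ has dimension at most $\dim U+\sigma(a)$. Hence $\{x:\rank H_a(x)=\rho\}$ has dimension at most $\rho+\sigma(a)$.
\item The set $\{(a,x,y):a\neq0,\ H_a(x)y=0\}$ has dimension at most $n+R$.
\item If $a\neq0$, then affine $n$-space is a union of $O(1)$ smooth locally closed sets $\mathcal W$ of bounded complexity, on each of which $\rank H_a(y)$ is constant and $\dim(T_y\mathcal W\cap\ker H_a(y))\leq\sigma(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $p$ is large it suffices to work over $\mathbb C$. Let $Z_0$ be a component of $Z$, and $A$ the closure of its projection to the $a$-space. The function $a\cdot c(x)$ vanishes on $Z$ by Euler's identity, and its differential there is $c(x)\cdot da$. By generic smoothness, $c(x)$ is therefore orthogonal to $T_aA$ at a general point $(a,x)$ of $Z_0$.

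Let $F$ be the component, through such a point, of the fibre of $Z_0$ over $a$. It is a cone of dimension $\dim Z_0-\dim A$, and $c(F)\subset(T_aA)^\perp$. So $F\cap\{c=0\}$ is cut out of $F$ by $R-\dim A$ forms. This intersection is $\{0\}$ because $V(c)$ is a smooth complete intersection. Thus $\dim Z_0\leq R$. It follows that the cone $\{a\neq0:\sigma(a)\geq j\}$ has dimension at most $R-j$, which gives the other assertions.

(ii), (iii) Each component is stable under scaling $(x,y)$, and so meets the diagonal $x=y$. This diagonal has codimension $\dim U$ in (ii) and $n$ in (iii), and on it the equation becomes $\nabla(a\cdot c)(x)=0$.

(iv) The matrix $H_a(y)$ is the derivative of the homogeneous map $\nabla(a\cdot c)$, all of whose fibres have dimension at most $\sigma(a)$. In characteristic zero, generic smoothness shows that every subvariety has a dense open subset $\mathcal W$ with the required properties. Noetherian induction then gives a finite decomposition. If the complexity could not be bounded for large $p$, there would be no finite decomposition over some ultraproduct of the fields $\overline\F_p$. That is impossible, as this ultraproduct is algebraically closed of characteristic zero.
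\end{proof}

\section{Complete sums to a prime modulus}\label{sec:complete}

In this section $g\in\F_p[x]$ is a cubic polynomial with leading form $a\cdot c$, where $a\neq0$. We put $\psi(x)=e(g(x)/p)$ and $\sigma=\sigma(a)$. We have
\begin{equation}\label{eq:deligne}
\sum_{x\in\F_p^n}\psi(x)\ll p^{(n+\sigma)/2}.
\end{equation}
For $\sigma=0$ this is Deligne's theorem \cite[Th\'eor\`eme~8.4]{Deligne}. In general one applies that theorem on each coset of a subspace of codimension $\sigma$ on which $a\cdot c$ is nonsingular. Such a subspace exists over $\F_p$ by Bertini's theorem, as $p$ is large.

For a function $\phi$ on $(\Z/q\Z)^n$ set
\[
K_\phi(y,z)=\E_{x\bmod q}\,\phi(x+y)\overline{\phi(x)}e(-z\cdot x/q).
\]
Then $K_\psi(y,z)$ is a Gauss sum. Its modulus is $p^{-\frac12\rank H_a(y)}$ if the equation
\begin{equation}\label{eq:crit}
H_a(y)x+\nabla g(y)-\nabla g(0)=z
\end{equation}
is soluble in $x$, and it vanishes otherwise. We first show that it has square-root size on average over boxes, even very skew ones.

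\begin{lemma}\label{lem:box}
Let $e_1,\dots,e_n,f_1,\dots,f_n$ be a symplectic basis of $\F_p^{2n}$ for a nonzero multiple of $\omega$. Let $E_i,F_i\geq1$ satisfy $\min(E_i,p)\min(F_i,p)\gg p$ for each $i$. Then
\[
\E_{|j_i|\leq E_i,\ |k_i|\leq F_i}\Big|K_\psi\Big(\sum_i(j_ie_i+k_if_i)\Big)\Big|^2\ll p^{\sigma-n}.
\]
\end{lemma}

\begin{proof}
Take a set $\mathcal W$ from Lemma~\ref{lem:geom}(iv), on which the rank is $\rho$, and put $d=(n-\rho-\sigma)_+$. Let $\Sigma$ be the set of $(y,z)$ with $y\in\mathcal W$ for which \eqref{eq:crit} is soluble. It suffices to show that a proportion $O(p^{-d})$ of the box lies in $\Sigma$.

The set $\Sigma$ is an affine bundle over $\mathcal W$. Let $\mathcal T$ be its tangent space at $(y,z)$. This projects onto $T_y\mathcal W$, with kernel $0\times\operatorname{im}H_a(y)$. So the $\omega$-orthogonal complement $\mathcal T^\omega$ projects onto $\ker H_a(y)$ and contains $0\times(T_y\mathcal W)^\perp$. By Lemma~\ref{lem:geom}(iv), the pairing between $\ker H_a(y)$ and $(T_y\mathcal W)^\perp$ has rank at least $d$. Hence $\omega$ has rank at least $2d$ on $\mathcal T^\omega$, and $\omega^{\wedge d}$ is nonzero there.

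Write $v^*=\omega(v,\cdot)$. Then $\omega^{\wedge d}$ is a linear combination of the forms $\bigwedge_{i\in J}e_i^*\wedge f_i^*$ with $\#J=d$, so one of these is nonzero on $\mathcal T^\omega$. For this $J$, the span $L_J$ of the $e_i,f_i$ with $i\in J$ meets $\mathcal T$ only in $0$. Thus $(y,z)$ is an isolated point of $\Sigma\cap((y,z)+L_J)$.

For a given $J$, each translate of $L_J$ contains $O(1)$ such isolated points. The proportion of the box which they account for is therefore
\[
\ll\prod_{i\in J}\min(E_i,p)^{-1}\min(F_i,p)^{-1}\ll p^{-d}.\qedhere
\]
\end{proof}

Next we average $\psi$ over translates. Fix an integer $m$ prime to $p$. For $(y,z)\in\Z^{2n}$ define a unitary operator on functions modulo $p$ by
\begin{equation}\label{eq:U}
\mathcal U(y,z)\phi(x)=\phi(x+my)\,e\big(-(x+\tfrac12my)\cdot z/p\big).
\end{equation}
One checks that $\mathcal U(v)\mathcal U(v')=\mathcal U(v+v')$ whenever $\omega(v,v')=0$.

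\begin{lemma}\label{lem:average}
Let $v_i=(y_i,z_i)\in\Z^{2n}$, for $1\leq i\leq n$, be linearly independent modulo $p$, with $\omega(v_i,v_j)=0$ for all $i,j$. Given positive integers $J_i$ and complex numbers $\zeta_i$ of modulus $1$, put
\begin{equation}\label{eq:tilde}
\widetilde\psi=\prod_{i=1}^n\Big(\frac1{J_i}\sum_{0\leq j<J_i}\zeta_i^j\,\mathcal U(v_i)^j\Big)\psi.
\end{equation}
Then $\|\widetilde\psi\|_2^2\ll p^\sigma/(J_1\cdots J_n)$ in each of the following cases:
\begin{enumerate}[(a)]
\item $J_i\leq p^{1/2}$ for all $i$;
\item $J_i\leq p$ for all $i$, and the $y_i$ with $J_i>1$ are linearly independent modulo $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Expanding the square gives
\begin{equation}\label{eq:expand}
J_1\cdots J_n\|\widetilde\psi\|_2^2\leq\sum_{|j|\leq p^{1/2}}\Big|K_\psi\Big(\sum_ij_i(my_i,z_i)\Big)\Big|.
\end{equation}
Let $\mathcal L\subset\overline\F_p^{2n}$ be the span of the $(my_i,z_i)$, and $U$ the span of the $y_i$. Consider the variety of triples $(x,y,z)$ satisfying \eqref{eq:crit} with $(y,z)\in\mathcal L$. As $\mathcal L$ is isotropic, $y$ determines $z$ modulo $U^\perp$. So for given $y$ the vector $x$ is confined to an affine space of dimension
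\[
n-\dim H_a(y)U=n-\dim U+\dim(U\cap\ker H_a(y)).
\]
Moreover $x,y$ determine $z$. By Lemma~\ref{lem:geom}(ii) the variety has dimension at most $n+\sigma$. Hence the $(y,z)\in\mathcal L$ for which $\rank H_a(y)=\rho$ and \eqref{eq:crit} is soluble form a set of dimension at most $\rho+\sigma$. They contribute $O(p^{(\rho+\sigma)/2}p^{-\rho/2})$ to \eqref{eq:expand}, which is enough.

(b) Since $y_i\cdot z_j=y_j\cdot z_i$, there is a symmetric matrix $B$ over $\F_p$ with $2mBy_i=z_i$ whenever $J_i>1$. The functions $\chi_t(x)=e((x^TBx+t\cdot x)/p)$, for $t\in\F_p^n$, form an orthonormal basis. If $J_i>1$ then $\mathcal U(v_i)\chi_t=\zeta_i'e(mt\cdot y_i/p)\chi_t$, where $\zeta_i'$ does not depend on $t$. By \eqref{eq:deligne} the coefficients of $\psi$ in this basis are $O(p^{(\sigma-n)/2})$. Thus
\[
\|\widetilde\psi\|_2^2\ll p^\sigma\,\E_t\prod_{i:J_i>1}\Big|\frac1{J_i}\sum_{0\leq j<J_i}(\zeta_i\zeta_i')^je(jmt\cdot y_i/p)\Big|^2=\frac{p^\sigma}{J_1\cdots J_n},
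\]
because the residues $t\cdot y_i$ are independent and uniformly distributed.
\end{proof}

\section{Intermission: Symplectic lattices}\label{sec:lattices}

For a real symmetric $n\times n$ matrix $M$ and $W>0$, let
\[
\Lambda(M,W)=\{(W^{-1}y,\ W(My+z)):y,z\in\Z^n\}.
\]
We call $(y,z)$ the \emph{label} of the corresponding vector; passing to labels preserves $\omega$. For $i\leq n$, let $\lambda_i$ be the smaller of $1$ and the $i$th successive minimum. If $W\geq1$ then $W^{-1}\leq\lambda_1\leq\dots\leq\lambda_n\leq1$.

By Siegel's reduction theory for $\mathrm{Sp}_{2n}(\Z)$ (see \cite{Siegel} or \cite[\S3]{MW}), the lattice has a symplectic basis $e_1,\dots,e_n,f_1,\dots,f_n$ with
\begin{equation}\label{eq:basis}
|e_i|\asymp\lambda_i,\qquad|f_i|\asymp\lambda_i^{-1}.
\end{equation}
If $\sum(j_ie_i+k_if_i)$ has norm at most $L$, then pairing with the basis gives $j_i\ll L/\lambda_i$ and $k_i\ll L\lambda_i$. So the number of lattice vectors of norm at most $L$ is
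\begin{equation}\label{eq:ball}
\asymp\prod_{i\leq n}(1+L/\lambda_i)(1+L\lambda_i).
\end{equation}
In particular, if $Y,Z\gg1$ and $YZ=W^2$, then
\begin{equation}\label{eq:shrink}
Y^{-n}\#\{|y|\leq Y:\|My\|\leq Z^{-1}\}\asymp\prod_{i\leq n}\Big(\frac1Y+\frac1Z+\frac1{W\lambda_i}\Big).
\end{equation}
This is a form of Davenport's shrinking lemma \cite[Lemma~12.6]{Davenport}.

In the next two lemmas $1\leq W\leq P$, and the $\lambda_i$ belong to $\Lambda(H_\gamma(h),W)$, where $\gamma\in\T^R$ and $h\in\Z^n$. The first is a variant of the moment estimate of Kim and Yeon~\cite{KY}, which concerns $(\lambda_1\cdots\lambda_n)^{-\kappa}$ for $\kappa<2R/n$ and a fixed system of quadrics. We too follow the strategy of \cite{EMM}. We average over sublattices defined modulo a prime, which makes it easy to keep track of $h$.

\begin{lemma}\label{lem:moment}
We have
\[
\E_h\int_{\T^R}(\lambda_1\cdots\lambda_{2R})^{-1}\,d\gamma\ll P^\eps.
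\]
\end{lemma}

\begin{proof}
\emph{Choice of a prime.} The points $h$ of $\mathbb A^n_\Z$ at which the variety $\{(b,y):b\neq0,\ H_b(h)y=0\}$ has dimension at least $R+d$ form a constructible set. Let $\mathcal Y_d$ be its closure. Over $\mathbb Q$ this has dimension at most $n-d$, by Lemma~\ref{lem:geom}(iii). Given $h\in\Z^n$ with $|h|\leq2P$, let $d\geq0$ be least such that $h\notin\mathcal Y_{d+1}(\mathbb Q)$. Each $d$ arises from $O(P^{n-d})$ vectors $h$. So it suffices to fix $h$ and bound the integral by $O(P^\eps W^d)$.

One of a fixed finite set of equations for $\mathcal Y_{d+1}$ takes a nonzero value at $h$, of size $P^{O(1)}$. Choose a prime $\ell\in[P^\eps,2P^\eps]$ not dividing this value. Then for $\nu\geq1$ we have
\begin{equation}\label{eq:corank}
\#\{b\in\F_\ell^R:\dim\ker H_b(h)\geq\nu\}\ll1+\ell^{R-(\nu-d)_+}.
\end{equation}

\emph{A height function.} For a primitive subgroup $\Gamma$ of rank $k$ in a lattice $\Lambda\subset\R^{2n}$, put $f(\Gamma)=5n^2k^2-\log_\ell\covol\Gamma$, with $f(0)=0$. Let $F(\Lambda)$ be the value at $2R$ of the least concave majorant of the points $(\rank\Gamma,f(\Gamma))$. There is an affine function $L$ with $L(2R)=F(\Lambda)$ and $f(\Gamma)\leq L(\rank\Gamma)$ for all $\Gamma$. Call $\Gamma$ \emph{prominent} if $f(\Gamma)\geq L(\rank\Gamma)-4n^2$.

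There is at most one prominent subgroup of each rank $k$. For suppose $\Gamma,\Gamma'$ were two, and let $\Gamma''$ be the saturation of their sum. Then $\Gamma\cap\Gamma'$ and $\Gamma''$ have ranks $k-i$ and $k+i$ with $i\geq1$. The product of their covolumes is at most $\covol\Gamma\covol\Gamma'$, by \cite[Lemma~5.6]{EMM}. This gives the contradiction
\[
2L(k)\geq f(\Gamma\cap\Gamma')+f(\Gamma'')\geq f(\Gamma)+f(\Gamma')+10n^2>2L(k).
\]

\emph{One step.} For $W'\geq1$ and $b\in\{0,\dots,\ell-1\}^R$ put
\[
\Lambda=\Lambda(H_\gamma(h),W'),\qquad\Lambda_b=\Lambda(H_{(\gamma+b)/\ell}(h),\ell^{1/2}W').
\]
Then $\ell^{1/2}\Lambda_b$ consists of the vectors of $\Lambda$ whose labels lie, modulo $\ell$, in the graph $z=H_b(h)y$. So $\Gamma\mapsto\Gamma_b=\R\Gamma\cap\Lambda_b$ is a bijection between primitive subgroups. If $\Gamma$ has rank $k$ and its reduction meets the graph in dimension $j$, then
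\[
f(\Gamma_b)=f(\Gamma)+\tfrac12\nu_b(\Gamma),\qquad\text{where }\nu_b(\Gamma)=2j-k\in[-k,k].
\]
If $\nu_b(\Gamma)$ and $\nu_{b'}(\Gamma)$ are both at least $\nu$, then the two graphs meet in dimension at least $\nu$, and so $\dim\ker H_{b-b'}(h)\geq\nu$. By \eqref{eq:corank},
\begin{equation}\label{eq:local}
\E_b\,\ell^{\frac12\min(2R,\nu_b(\Gamma))}\ll1+\sum_{\nu=1}^{2R}\ell^{\nu/2}\big(\ell^{-R}+\ell^{-(\nu-d)_+}\big)\ll\ell^{d/2}.
\end{equation}

We can write $F(\Lambda_b)=\sum_i\tau_if(\Gamma^{(i)}_b)$ with one or two terms, where $\sum\tau_i=1$, $\sum\tau_i\rank\Gamma^{(i)}=2R$ and $\tau_i\geq1/(2n)$. Since $|f(\Gamma_b)-f(\Gamma)|\leq n$ for every $\Gamma$, we have $\sum\tau_if(\Gamma^{(i)})\geq F(\Lambda)-2n$. It follows that each $\Gamma^{(i)}$ is prominent in $\Lambda$. Moreover
\[
F(\Lambda_b)-F(\Lambda)\leq\tfrac12\sum_i\tau_i\nu_b(\Gamma^{(i)})\leq\tfrac12\min\big(2R,\max_i\nu_b(\Gamma^{(i)})\big).
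\]
Summing \eqref{eq:local} over the prominent subgroups gives $\E_b\,\ell^{F(\Lambda_b)}\ll\ell^{d/2}\ell^{F(\Lambda)}$.

\emph{Iteration.} We have shown that replacing $W'$ by $\ell^{1/2}W'$ multiplies $\int\ell^{F(\Lambda)}d\gamma$ by $O(\ell^{d/2})$. This integral is at most $\ell^{O(1)}$ when $1\leq W'<\ell^{1/2}$, and from a suitable such $W'$ we reach $W$ in at most $2/\eps$ steps. At that point the integral is $O(\ell^{O(1)}W^d)$. Finally $\ell^{F(\Lambda)}\gg(\lambda_1\cdots\lambda_{2R})^{-1}$ by \eqref{eq:basis}.
\end{proof}

The second lemma limits how many of the $\lambda_i$ can be very small. It rests on an integer analogue of the subadditivity of analytic rank, for which see Lovett~\cite{Lovett}.

\begin{lemma}\label{lem:half}
For all $\gamma\in\T^R$ outside a set of measure $O(P^{-R})$ we have
\[
\E_h(\lambda_1\cdots\lambda_n)^{-1}\ll W^{(n+R)/2}.
\]
\end{lemma}

\begin{proof}
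Let $b_\gamma(X,Y,Z)$ be the proportion of integer pairs with $|h|\leq X$ and $|y|\leq Y$ for which $\|H_\gamma(h)y\|\leq Z^{-1}$. By \eqref{eq:shrink}, the average in the lemma is $\asymp W^nb_\gamma(2P,W,W)$.

If $A,A'$ are sets of integer vectors of norm at most $X$, then some translate of $A'$ meets $A$ in $\gg X^{-n}\#A\#A'$ points. So $(A-A)\cap(A'-A')$ has at least this many elements. Now count triples $(h,y,y')$ with both $\|H_\gamma(h)y\|$ and $\|H_{\gamma'}(h)y'\|$ small. Apply the observation first to the variable $h$, for fixed $y,y'$, and then to $y$ and $y'$, for fixed $h$. This yields
\[
b_\gamma(2P,W,W)\,b_{\gamma'}(2P,W,W)\ll b_{\gamma-\gamma'}(4P,2W,W/8)\ll b_{\gamma-\gamma'}(W,2W,P/2),
\]
where the last step is \eqref{eq:shrink} for the matrices $H_{\gamma-\gamma'}(y)$.

Take a prime $p\in[P/4,P/2)$, and suppose that $\gamma-\gamma'=a/p$ with $a\not\equiv0\bmod p$. The pairs counted on the right satisfy $H_a(h)y\equiv0\bmod p$. By Lemma~\ref{lem:geom}(i) and (ii), their proportion is $O(W^{R-n})$. So $b_\gamma(2P,W,W)\ll W^{(R-n)/2}$ for all but at most one $\gamma$ in each coset of $p^{-1}\Z^R/\Z^R$.
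\end{proof}

\section{Cubic sums with a real quadratic part}\label{sec:sums}

Let $Q=P^\theta$ with $\frac15\leq\theta\leq1$. Let $k\in\{2,3\}$ and $q=p_1\cdots p_k$, where the $p_j$ are distinct primes in $[Q,2Q]$. A \emph{weight} is a smooth function on $\R^n$, supported in a ball of radius $O(1)$ about the origin, whose derivatives of each fixed order are $O(1)$. We study
\[
I=P^{-n}\sum_{x\in\Z^n}w(x/P)\,\phi_1(x)\cdots\phi_k(x)\,e(\tfrac12x^TMx+\xi\cdot x),
\]
where $w$ is a weight, $\phi_j$ is a function modulo $p_j$, $M$ is real and symmetric, and $\xi\in\R^n$. All estimates are uniform in $M$ and $\xi$.

Put $\Lambda=\Lambda(qM,Pq^{-1/2})$. Take a basis as in \eqref{eq:basis}, and let $v_i=(y_i,z_i)$ be the label of $e_i$. Write the numbers $\lambda_i$ of $\Lambda$ as $Q^{-s_i}$, and those of $\Lambda(q^2M,P/q)$ as $Q^{-t_i}$. Both sequences $s_i,t_i$ are nonnegative and nonincreasing. We have $s_1\leq1/\theta-k/2$ if $q\leq P^2$, and $t_1\leq1/\theta-k$ if $q\leq P$.

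\begin{lemma}\label{lem:vdc}
Let $\phi=\phi_2\cdots\phi_k$, a function modulo $q/p_1$. Then
\[
|I|^2\ll(Q/P)^n\|\phi_1\|_2^2\sum_{(y,z)}|K_\phi(p_1y,z)|,
\]
where the sum is over integer vectors with $|y|\ll P/Q$ and $|qMy+z|\leq Q^{k-1}P^{\eps-1}$. These are labels of vectors in $\Lambda$ of norm $O(Q^{k/2-1}P^\eps)$.
\end{lemma}

\begin{proof}
Split $x$ into classes modulo $p_1$ and apply Cauchy's inequality. With $w_y(u)=w(u+p_1y/P)\overline{w(u)}$, this gives
\[
|I|^2\leq P^{-2n}p_1^n\|\phi_1\|_2^2\sum_{|y|\ll P/Q}\Big|\sum_xw_y(x/P)\phi(x+p_1y)\overline{\phi(x)}e(p_1x^TMy)\Big|.
\]
By Poisson summation the inner sum equals
\[
P^n\sum_{z\in\Z^n}K_\phi(p_1y,z)\,\widehat{w_y}\big(-Pp_1(qMy+z)/q\big).
\]
Since $\widehat{w_y}$ decays rapidly, the terms outside the stated range contribute less in total than the bound for $(y,z)=(0,0)$.
\end{proof}

Before applying this lemma we may average any $\phi_j$ along the short vectors of $\Lambda$. Put
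\[
u_i=\min\big(1,(s_i+1-k/2)_+\big).
\]

\begin{lemma}\label{lem:smooth}
Fix $j\leq k$ and integers $1\leq J_i\leq Q^{u_i}$. Define $\widetilde\phi_j$ by \eqref{eq:U} and \eqref{eq:tilde}, with $p=p_j$ and $m=q/p_j$. Then $|I|\ll\sup|\widetilde I|$. Here $\widetilde I$ is the sum $I$ with $\phi_j$ replaced by $\widetilde\phi_j$ and $w$ by another weight, and the supremum is over this weight and the $\zeta_i$.
\end{lemma}

\begin{proof}
Let $(y,z)=\sum l_iv_i$ with $0\leq l_i<J_i$. If $J_i>1$ then $J_i|e_i|\ll Q^{1-k/2}$. Hence $my\ll P$, and $\beta=(qMy+z)/p_j$ satisfies $\beta\ll1/P$.

Replace $x$ by $x+my$ in $I$. This does not change the functions to the other prime moduli. Since $mMy=\beta-z/p_j$, the effect is to multiply the sum by $e(m\xi\cdot y)$, to replace $\phi_j$ by $\mathcal U(y,z)\phi_j$, and to replace $w(x/P)$ by
\[
w\big((x+my)/P\big)\,e\big((x+\tfrac12my)\cdot\beta\big).
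\]
This is a smooth function of $x/P$ and of the ratios $l_i/J_i$ with $J_i>1$, and its derivatives are bounded. Multiply it by a smooth cutoff in those ratios and apply Fourier inversion in them. It becomes an integral, of total mass $O(1)$, of weights in $x/P$ multiplied by characters in the $l_i$. Averaging over the $l_i$ gives the result.
\end{proof}

\begin{proposition}\label{prop:sums}
Let $\phi_j=e(g_j/p_j)$, where $g_j\in\F_{p_j}[x]$ is cubic with leading form $a_j\cdot c$ and $a_j\neq0$. Put $D=\prod_jp_j^{\sigma(a_j)}$.
\begin{enumerate}[(i)]
\item If $\frac12\leq\theta\leq1$, then $|I|^2\ll P^\eps(Q/P)^{n-R+1}$.
\item If $k=2$ and $\theta\leq0.4$, then
\[
|I|^2\ll P^\eps D(Q/P)^nQ^{(t_1^2+\dots+t_n^2)/4}.
\]
\item Let $k=3$. Suppose that $r=1$ and $\frac{100}{401}\leq\theta\leq0.3$, or that $r=2$ and $0.38\leq\theta\leq0.4$. Then
\[
|I|^2\ll P^\eps D(Q/P)^{16R}Q^{2(s_1+\dots+s_{2R})/r}.
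\]
\end{enumerate}
\end{proposition}

\begin{proof}
When $k=3$, the Chinese remainder theorem gives
\begin{equation}\label{eq:crt}
|K_{\phi_2\phi_3}(p_1y,z)|\leq|K_{\phi_2}(p_1y,p_3^{-1}z)|^2+|K_{\phi_3}(p_1y,p_2^{-1}z)|^2.
\end{equation}

\emph{Part (i).} We use only $\|\phi_1\|_2=1$ about the first function. So we may assume that $k=3$, by inserting a further prime with $\phi_1=1$ if necessary. In Lemma~\ref{lem:vdc}, the vector $y$ runs over a cube of side $O(P/Q)$, and $z$ over a cube of side $O(P^\eps Q^2/P)$. Both $P/Q$ and $Q^2/P$ lie in $[1,Q]$.

Consider either term of \eqref{eq:crt}. By Lemma~\ref{lem:geom}, the Hessian has rank $\rho$ for $O((P/Q)^{\rho+R-1})$ vectors $y$. For each of these, \eqref{eq:crit} leaves $O(P^\eps(Q^2/P)^\rho)$ vectors $z$, and each pair contributes $O(Q^{-\rho})$. The total is $O(P^\eps(P/Q)^{R-1})$, as required.

\emph{Linear dependence among the $y_i$.} Say that $i$ is \emph{new} at $p_j$ if $y_i$ is not in the span of $y_1,\dots,y_{i-1}$ modulo $p_j$. Take $J_i=\lfloor Q^{u_i}\rfloor$ for these $i$, and $J_i=1$ for the others. Then Lemma~\ref{lem:average}(b) gives
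\begin{equation}\label{eq:gain}
\|\widetilde\phi_j\|_2^2\ll p_j^{\sigma(a_j)}\prod_{i\text{ new at }p_j}Q^{-u_i}.
\end{equation}
Let $d_i$ be the number of primes $p_j$ at which $i$ is new. In $\Z e_1+\dots+\Z e_l$, the vectors whose labels have $y\equiv0\bmod q$ form a subgroup of index $\asymp Q^{d_1+\dots+d_l}$. Multiplied by $q^{-1/2}$, it becomes a subgroup of $\Lambda(q^2M,P/q)$ of rank $l$, and so has covolume $\gg Q^{-t_1-\dots-t_l}$. Therefore
\[
\sum_{i\leq l}d_i\geq\sum_{i\leq l}(s_i+k/2-t_i)-O(1/\log Q)\qquad(1\leq l\leq n).
\]
The $u_i$ are nonincreasing and lie in $[0,1]$, so partial summation gives
\begin{equation}\label{eq:abel}
\sum_iu_id_i\geq\sum_iu_i(s_i+k/2-t_i)-O(1/\log Q).
\end{equation}

\emph{Part (ii).} Apply Lemma~\ref{lem:smooth} to both functions, as in \eqref{eq:gain}. Then apply Lemma~\ref{lem:vdc}, with the trivial bound $|K_\phi|\leq\|\phi\|_2^2$. By \eqref{eq:ball} the sum there has $O(P^\eps Q^{\sum s_i})$ terms. Hence
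\[
|I|^2\ll P^\eps D(Q/P)^nQ^{\sum(s_i-u_id_i)}.
\]
Now use \eqref{eq:abel}. Since $u_i=\min(1,s_i)$, we have
\[
s_i-u_i(s_i+1-t_i)=u_it_i-u_i^2\leq t_i^2/4.
\]

\emph{Part (iii).} The vectors in Lemma~\ref{lem:vdc} lie in a box, with respect to the basis \eqref{eq:basis}, whose sides are $E_i\asymp P^\eps Q^{1/2+s_i}$ and $F_i\asymp P^\eps Q^{(1/2-s_i)_+}$. It has $O(P^\eps Q^{n+\sum(s_i-1/2)_+})$ points, and Lemma~\ref{lem:box} applies to each term of \eqref{eq:crt}. We obtain
\begin{equation}\label{eq:shape}
|I|^2\ll P^\eps D(Q/P)^nQ^{\Phi_1+\dots+\Phi_n}
\end{equation}
for each of the following three sequences:
\begin{align}
\Phi_i&=(s_i-1)_+,\label{eq:A}\\
\Phi_i&=(s_i-\tfrac12)_+-\tfrac13u_id_i,\label{eq:B}\\
\Phi_i&=(s_i-\tfrac12)_++1-u_id_i.\label{eq:C}
\end{align}
For \eqref{eq:A}, average $\phi_1$ with $J_i=\lfloor Q^{\min(u_i,1/2)}\rfloor$, and use Lemmas~\ref{lem:average}(a) and~\ref{lem:box}. For \eqref{eq:B}, average $\phi_1$ as in \eqref{eq:gain}, use Lemma~\ref{lem:box}, and take the geometric mean over the three choices of the prime called $p_1$. For \eqref{eq:C}, average all three functions as in \eqref{eq:gain}, and bound $K_\phi$ trivially.

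If $r=2$ then $s_i\leq8/7$, so \eqref{eq:A} gives $\Phi_i\leq s_i/8$. Thus $\sum_{i\leq16R}\Phi_i\leq\sum_{i\leq2R}s_i$. The factors $Q^{1+\Phi_i}/P$ with $i>16R$ are at most $1$, and the result follows.

Let $r=1$, so that $s_i\leq2.51$ and $t_i\leq1.01$. Put $s=s_{2R}$. We claim that \eqref{eq:shape} holds with some sequence satisfying
\begin{equation}\label{eq:claim}
\Phi_i\leq s/4+(s_i-s)_+.
\end{equation}
This gives $\sum_{i\leq16R}\Phi_i\leq2\sum_{i\leq2R}s_i$, and the other factors can be discarded as before.

If $s\leq4/3$ then \eqref{eq:A} satisfies \eqref{eq:claim}. Otherwise, combine \eqref{eq:B} and \eqref{eq:C} with coefficients $1-\kappa$ and $\kappa$, where $0\leq\kappa\leq0.4$. By \eqref{eq:abel} we may take
\[
\Phi_i=(s_i-\tfrac12)_++\kappa-\tfrac13(1+2\kappa)u_i(s_i+\tfrac12)+0.006.
\]
If $s_i\geq3/2$ then $u_i=1$, and
\[
\Phi_i=\tfrac23(1-\kappa)(s_i-1)+0.006.
\]
If $s_i\leq3/2$ then $u_i=(s_i-\frac12)_+$, and
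\[
\Phi_i=\kappa+\tfrac23(1-\kappa)u_i-\tfrac13(1+2\kappa)u_i^2+0.006\leq\kappa+\frac{(1-\kappa)^2}{3+6\kappa}+0.006.
\]
So \eqref{eq:claim} holds provided that the last two entries in the relevant row of the following table are at most $s/4-0.006$, which they are.
\[
\begin{array}{c|c|c|c}
\text{range of }s&\kappa&\kappa+(1-\kappa)^2/(3+6\kappa)&\frac23(1-\kappa)(s-1)\\\hline
{[4/3,\ 1.6]}&0.1&0.325&0.6(s-1)\\
{[1.6,\ 1.9]}&0.25&0.375&0.5(s-1)\\
{[1.9,\ 2.51]}&0.4&7/15&0.4(s-1)
\end{array}
\]
This proves the claim.
\end{proof}

\section{The measure of the set of large values}\label{sec:final}

Let $X=P^{-Ru}$ with $u\geq0$, and put $A=\{\alpha\in\T^R:|S(\alpha)|>X\}$. Write $G_q=q^{-1}\Z^R/\Z^R$. Call two points \emph{$q$-neighbours} if their difference has order exactly $q$. Define $Y_q(\alpha)$ to be $q^{-R}$ times the largest number of $q$-neighbours in $A$ possessed by a point of $A\cap(\alpha+G_q)$, and to be $0$ if there is no such point. As before, all primes lie in $[Q,2Q]$.

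\begin{lemma}\label{lem:count}
\begin{enumerate}[(a)]
\item If $q$ is a product of three distinct primes, then
\[
\meas A\ll Q^{-R}+\int_{\T^R}Y_q.
\]
\item Let $l\in\{2,3\}$ and take $l+1$ distinct primes. Then
\[
\meas A\ll Q^{-lR}+\sum_q\int_{\T^R}Y_q,
\]
where $q$ runs over the products of at least $2$ and at most $l$ of these primes.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) All but $O(Q^{2R})$ elements of $G_q$ have order $q$. So the coset $\alpha+G_q$ contains at most $q^RY_q(\alpha)+O(Q^{2R})$ points of $A$.

(b) We work in one coset at a time of the finite group generated by the $G_q$, and integrate at the end. Start with $B=A$. Whenever some coset $\alpha+G_q$ meets $B$ in at least one and at most $10q^RY_q(\alpha)$ points, delete those points from $B$. Each coset is emptied at most once, so the deleted points have measure at most $10\sum_q\int Y_q$.

When the process stops, put $m_q(\alpha)=\#(B\cap(\alpha+G_q))$. For each of our products $q$, a point $\alpha\in B$ now has at most $m_q(\alpha)/10$ $q$-neighbours in $B$.

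Suppose that $\alpha\in B$ and $m_p(\alpha)\geq m_{p'}(\alpha)\geq2$ for two of the primes. Then $\frac9{10}m_{pp'}(\alpha)\leq2m_p(\alpha)$. A $p'$-neighbour of $\alpha$ in $B$ is a $pp'$-neighbour of each $p$-neighbour of $\alpha$. Hence
\[
m_p(\alpha)-1\leq\tfrac1{10}m_{pp'}(\alpha)\leq\tfrac29m_p(\alpha),
\]
which is impossible. So $m_p(\alpha)=1$ for some $l$ of the primes. Their product $q$ has at most four composite divisors, so $m_q(\alpha)\leq1+\frac4{10}m_q(\alpha)$, and $m_q(\alpha)=1$. The points of $B$ with $m_q(\alpha)=1$ have measure at most $q^{-R}$. Thus $\meas B\ll Q^{-lR}$.
\end{proof}

\begin{lemma}\label{lem:repulsion}
Let $q$ be a product of $k\in\{2,3\}$ distinct primes, and let $Q=P^\theta$.
\begin{enumerate}[(i)]
\item Let $\eps\leq u\leq15/8$ and $\theta=1-4u/15$. Then $Y_q=0$ for $P$ large in terms of $\eps$.
\item Suppose that $k=3$ and $r,\theta$ are as in Proposition~\ref{prop:sums}(iii), or that $k=r=2$ and $\theta=0.4$. Then
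\[
\int_{\T^R}Y_q\ll P^{-2rR(4-4\theta-u)+\eps}.
\]
\item Suppose that $k=2$, $\theta\leq0.4$, $1\leq r\leq2$ and $r(1/\theta-2)\leq32/21$. Then the bound in (ii) holds with $P^{-R}$ added to its right-hand side.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha$ and $\alpha'=\alpha+\sum_ja_j/p_j$ be $q$-neighbours in $A$, so that $a_j\not\equiv0\bmod p_j$ for each $j$. We have
\[
S(\alpha')\overline{S(\alpha)}=P^{-2n}\sum_{|h|\leq2P}\sum_xe\Big(\alpha\cdot\big(c(x+h)-c(x)\big)+\sum_j\frac{a_j\cdot c(x+h)}{p_j}\Big),
\]
where $x$ runs over the box $P\mathscr B\cap(P\mathscr B-h)$. Insert a weight equal to $1$ on $[-1,1]^n$. The indicator of the box is an integral of characters $e(\xi\cdot x)$, of total mass $O((\log P)^n)$. Therefore
\begin{equation}\label{eq:two}
X^2\ll P^\eps\,\E_h\sup_\xi|I|,
\end{equation}
where $I$ is as in Proposition~\ref{prop:sums}, with $M=H_\alpha(h)$ and $g_j(x)=a_j\cdot c(x+h)$.

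In part (i) we have $X^2=(Q/P)^{15R/2}$ and $n-R+1\geq15R+1$. So \eqref{eq:two} contradicts Proposition~\ref{prop:sums}(i), and there are no $q$-neighbours.

For the other parts, write the bound in Proposition~\ref{prop:sums} as $|I|^2\ll P^\eps DB_h^2$. The quantity $B_h$ depends only on $h$ and on $q\alpha\in\T^R$. As $1\leq r\leq2$, it follows from \eqref{eq:two} that $1\ll P^\eps X^{-2r}D\,\E_hB_h^r$. Summing over $\alpha'$ and using \eqref{eq:sigma}, we get
\[
Y_q(\alpha)\ll P^\eps X^{-2r}\,\E_hB_h^r.
\]
Also $Y_q\leq1$. So it is enough to prove that
\begin{equation}\label{eq:goal}
\int\E_hB_h^r\,d\alpha\ll P^\eps(Q/P)^{8rR},
\end{equation}
where in part (iii) we may omit a set of measure $O(P^{-R})$.

Multiplication by $q$ preserves measure on $\T^R$. So for $k=3$, the bound \eqref{eq:goal} follows at once from Lemma~\ref{lem:moment} with $\gamma=q\alpha$.

Let $k=2$ and $T=1/\theta-2$. Then $t_i\leq T$ and
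\[
B_h^r=(Q/P)^{rn/2}Q^{r\sum t_i^2/8}.
\]
In part (ii) we have $rT=1$, so $rt_i^2/8\leq t_i/8$. Discarding the factors with $i>16R$, which are at most $1$, gives $B_h^r\leq(Q/P)^{8rR}Q^{t_1+\dots+t_{2R}}$. Now apply Lemma~\ref{lem:moment} with $\gamma=q^2\alpha$.

In part (iii) we claim that
\begin{equation}\label{eq:max}
\frac r8\sum_{i\leq n}t_i^2\leq\max\Big(\sum_{i\leq2R}t_i,\ \sum_{i\leq n}t_i-\frac{17RT}2\Big).
\end{equation}
Let $t$ be the mean of $t_1,\dots,t_{2R}$, and put $\Sigma=\sum_{i\leq n}t_i+2R(T-t)$. Using $t_i\leq T$ for $i\leq2R$ and $t_i\leq t$ for $i>2R$, we find that $\sum t_i^2\leq t\Sigma$. This proves \eqref{eq:max} if $r\Sigma\leq16R$. If $r\Sigma>16R$, then
\begin{align*}
\frac{rt\Sigma}8\leq\frac{rT\Sigma}8-2R(T-t)&=\sum_{i\leq n}t_i-\Big(1-\frac{rT}8\Big)\Sigma\\
&\leq\sum_{i\leq n}t_i-\Big(\frac{16}r-2T\Big)R,
\end{align*}
and \eqref{eq:max} follows because $16/r\geq21T/2$.

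The first term in the maximum is handled by Lemma~\ref{lem:moment}. For the second, Lemma~\ref{lem:half} shows that outside a set of measure $O(P^{-R})$ we have
\[
\E_hQ^{\sum t_i-17RT/2}\ll Q^{T(n-16R)/2}\leq(P/Q)^{r(n-16R)/2}.
\]
This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
We must show that
\begin{equation}\label{eq:final}
\meas A\ll P^{-R(3-(1-\eta)u)+\eps}.
\end{equation}
We will take $\eta\leq0.001$, so this is trivial for $u\geq3.004$.

For $\eps\leq u\leq15/8$, Lemma~\ref{lem:repulsion}(i) and Lemma~\ref{lem:count}(b) with $l=3$ give $\meas A\ll P^{-R(3-4u/5)}$. Since $A$ increases with $u$, this proves \eqref{eq:final} for all $u\leq15/8$.

For the remaining range, combine Lemma~\ref{lem:count} with parts (ii) and (iii) of Lemma~\ref{lem:repulsion}. Each row of the table below gives
\[
\meas A\ll P^{-R\mu}+P^{-2rR(4-4\theta-u)+\eps}.
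\]
The last column is an interval of $u$ on which both $\mu$ and $2r(4-4\theta-u)$ exceed $3-u$.
\[
\begin{array}{c|c|c|c|c}
\text{case of Lemma~\ref{lem:count}}&\theta&r&\mu&\text{range of }u\\\hline
\text{(a)}&100/401&1&100/401&(2.751,\ 3.0049)\\
\text{(a)}&0.28&1&0.28&(2.72,\ 2.76)\\
\text{(b)},\ l=2&0.284&1&0.568&(2.432,\ 2.728)\\
\text{(b)},\ l=2&0.35&7/4&0.7&(2.3,\ 2.44)\\
\text{(b)},\ l=3&0.38&2&1&(2,\ 2.306)\\
\text{(b)},\ l=3&0.4&2&1.2&(1.8,\ 2.2)
\end{array}
\]
In the third, fourth and fifth rows, $r(1/\theta-2)$ equals $108/71$, $3/2$ and $24/19$ respectively. All three are less than $32/21$, so Lemma~\ref{lem:repulsion}(iii) applies to the products of two primes. Every other modulus is covered by Lemma~\ref{lem:repulsion}(ii).

The six open intervals cover the compact interval $[15/8,\,3.004]$. By continuity, \eqref{eq:final} holds throughout it with an absolute constant $\eta>0$.
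\end{proof}

\end{document}
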